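\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathcal L}
\newcommand{\CC}{\mathcal C}
\newcommand{\NN}{\mathcal N}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\vol}{vol}

\title{\sl Modified logarithmic Sobolev inequalities and concentration\\
for convex functions of log-concave vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a convex function of a log-concave vector in $\R^n$ is as
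concentrated as its tangent planes, at every level of deviation and up to a
factor $C(\log\log n)^4$. Up to this factor, this settles the conjecture of
Lata{\l}a and Wojtaszczyk on the central moments of norms. For every
log-concave measure we deduce a modified logarithmic Sobolev inequality for
convex functions and a barycentric transportation inequality, both with a
universal additive constant. Their energy and cost are given by the Laplace
and Cram\'er transforms of the measure.
\end{abstract}

\section{Introduction}

Let $\mu$ be a probability measure on $\R^n$. A modified logarithmic Sobolev
inequality with energy $\Psi$ is an estimate of the form
\begin{equation}\label{mlsi}
\Ent_\mu(e^g)\le\int\Psi(\nabla g)\,e^g\,d\mu ,
\end{equation}
where $\Ent_\mu(F)=\int F\log F\,d\mu-\int F\,d\mu\,\log\int F\,d\mu$. A
quadratic $\Psi$ gives the inequality of Gross, and the energy suited to the
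exponential measure was found by Bobkov and Ledoux \cite{BL}. Gentil, Guillin
and Miclo \cite{GGM} covered the densities $e^{-|x|^\alpha}$, $1<\alpha<2$, on
the line, and derived concentration and transportation inequalities from
\eqref{mlsi}. They treated further potentials one at a time and asked for a
result valid for general convex potentials. For the line, see \cite{BR}.

In higher dimension the expected answer is that linear functions decide
everything. Let $X$ be a centered log-concave vector with law $\mu$, and let
$\Lambda(\theta)=\log\E e^{\theta\cdot X}$. Lata{\l}a and Wojtaszczyk \cite{LW}
conjectured that, if $\mu$ is even, it has Maurey's property $(\tau)$
\cite{Ma} with the cost $\Lambda^*(\cdot/C)$. They stated separately, as their
Conjecture~3, its main consequence: the central moments of any norm of $X$
should be bounded by the weak moments. More generally, for a convex function
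$g$ put
\[
\sigma_p(g)=\sup\{\|\theta\cdot X\|_p:\ \theta\in\partial g(x),\ x\in\R^n\}.
\]
The problem is to find the best $A$ such that, for all such $g$ and all
$p\ge1$,
\begin{equation}\label{main}
\|g(X)-\E g(X)\|_p\le A\,\sigma_p(g).
\end{equation}
Linear functions show that $\sigma_p(g)$ is the right quantity. For a Gaussian
vector, \eqref{main} is the inequality of Borell, Sudakov and Tsirelson.

A universal $A$ is known for even product measures and for $\ell_r$ balls
\cite{LW}; see also \cite{SST}. The recent solution of the
Kannan--Lov\'asz--Simonovits conjecture \cite{BKa,BKL,SZ,Mi} gives $A\le Cp$
at level $p$, and a theorem of Lata{\l}a and Nayar \cite{LN} gives
$A\le C\sqrt{1+n/p}$. Together they give $Cn^{1/3}$, the best general bound
that we found in the literature. Two other recent theorems are closely related.
Subgaussian log-concave measures satisfy \eqref{mlsi} with a dimension-free
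quadratic energy \cite{OA}. Zhang \cite{Zh} proved that
$\|N(X)\|_p\le\E N(X)+C\sigma_p(N)$ for every norm $N$. The latter does not see
fluctuations that are small compared with $\E N(X)$: for the Euclidean norm in
isotropic position it bounds the variance only by $C\sqrt n$.

Our main result is that \eqref{main} holds for every log-concave measure,
without symmetry, with
\[
A=A_n:=C\big(\log\log(20n)\big)^4 .
\]
This falls short of the full conjecture of \cite{LW} in two respects. The
factor $A_n$ is not bounded, and the function has to be convex.

In Section~\ref{s2} we recall the diffusion attached to the moment map of
$\mu$ and prove our main tool, a decoupling inequality
(Proposition~\ref{dec}). It allows us to evaluate a position-dependent convex
energy at an independent point, once its argument has been smoothed. Its
closest relative is the quadratic ``key inequality'' of \cite{Mi}, which
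suggested it. Our proof is different and is not restricted to quadratic
energies.

In Section~\ref{s3} we prove \eqref{main}. We follow the heat flow from a
perturbation of $\mu$ to $\mu$ through $O(\log\log n)$ time scales, and compare
consecutive scales by a coupling.

Finally, in Section~\ref{s4} we return to \eqref{mlsi}. We obtain it for
convex $g$ with $\Psi(\theta)=\max\Lambda(\pm CA_n\theta)+C$, together with the
corresponding infimum convolution and transportation inequalities.

\section{The moment map: definitions and general properties}\label{s2}

\subsection{Definitions and classical properties}

We write $a\lesssim b$ if $a\le Cb$ with $C$ universal, and we put
$L=\log(20n)$. For matrices, $\la\cdot,\cdot\ra$ and $|\cdot|$ are the
Hilbert--Schmidt product and norm. Relative entropy is denoted by
$H(\cdot|\cdot)$.

By Borell's lemma,
\begin{equation}\label{borell}
\|\theta\cdot X\|_k\lesssim\frac kp\,\|\theta\cdot X\|_p\qquad(k\ge p\ge1).
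\end{equation}
Expanding the exponential, we can therefore fix a universal $c_0\in(0,1)$ such
that
\[
\Lambda(4\theta)\le p\quad\text{on}\quad
T_p:=\{\theta:\ \|\theta\cdot X\|_p\le c_0p\}.
\]

\begin{defi}
Let an integer $p\ge1$ be given. For a random variable $Y\ge0$ we write
$Y\prec a$ if $\log\E e^{Y/a}\le p$.
\end{defi}

Up to universal factors in $a$, this means that $\|Y\|_k\le ak$ for all
integers $k\ge p$. If it holds under $\mathbb P$, then
$\E_{\mathbb Q}Y\le a\,(p+H(\mathbb Q|\mathbb P))$ for every probability
$\mathbb Q$.

Call $\mu=e^{-V}dx$ \emph{regular} if it is isotropic, $V$ is uniformly
convex, and each derivative of $V$ of order at least two is bounded. Every
isotropic log-concave measure is a limit of regular ones, with convergence of
all moments. Indeed, one truncates, convolves with a Gaussian, multiplies by a
Gaussian and normalizes. \emph{Until the end of Section~\ref{s34}, $\mu$ is
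regular.}

By \cite{CK} there is a convex function $\varphi$ such that
$x=\nabla\varphi(z)$ pushes the probability $e^{-\varphi}dz$ to $\mu$. We use
$x$ and $z$ as two coordinates for the same point. The matrix
$\tau=\nabla^2\varphi$ satisfies
\begin{equation}\label{ma}
\log\det\tau=V(x)-\varphi(z),\qquad\int\tau\,d\mu=I,
\end{equation}
and it lies between two positive multiples of $I$, see \cite[Section~2]{Mi}.
By interior estimates for \eqref{ma} on balls of radius $(1+|z|)^{-1}$, all
derivatives of $\varphi$ grow at most polynomially. These qualitative bounds
serve only to justify the computations.

We give the $x$-space the complete Riemannian metric $\tau^{-1}$, with distance
$d$ and Wasserstein distance $\mathcal W_2$. The columns of $E=\tau^{1/2}$ form
an orthonormal frame, and $D_1,\dots,D_n$ are the derivatives along them. For a
vector-valued $h$, $Dh$ is the matrix with columns $D_ih$. The weighted
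Laplacian is
\[
\LL=\Tr(\tau\nabla_x^2)-x\cdot\nabla_x
   =\Tr(\tau^{-1}\nabla_z^2)-\nabla V(x)\cdot\nabla_z .
\]
Its semigroup $P_t$ is reversible for $\mu$, and $P_tx=e^{-t}x$. We write
$\eta_t=\eta P_t$. From \cite{Ko}, see also \cite[Section~3]{Mi}, we take the
inequality
\begin{equation}\label{he}
\LL\tau\ge-\tau+Q,\qquad Q=\sum_i(D_i\tau)\tau^{-1}(D_i\tau),
\end{equation}
and the following bound on the Bakry--\'Emery Ricci tensor:
\begin{equation}\label{ric}
\mathrm{Ric}_\mu(v,v)\ge\tfrac12\,\tau^{-1}v\cdot v
+\tfrac14\,|E^{-1}(\partial_v\tau)E^{-1}|^2 .
\end{equation}
In particular $\tau\le e^tP_t\tau$, and the condition $CD(\frac12,\infty)$
holds. We shall use these standard consequences of it \cite{Ba,BGL}.
\begin{enumerate}
\item[(C1)] $H(\eta_t|\mu)\le e^{-t}H(\eta|\mu)$,
$\mathcal W_2^2(\eta,\mu)\le4H(\eta|\mu)$ and
$\mathcal W_2^2(\eta,\eta_t)\le tH(\eta|\mu)$. If $\eta_t=e^{f_t}\mu$, then
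$I_t=\int|Df_t|^2d\eta_t$ satisfies $\int_0^\infty I_t\,dt=H(\eta|\mu)$.
\item[(C2)] $\|P_th\|_k\le\|h\|_{k'}$ whenever $k-1\le e^t(k'-1)$.
\item[(C3)] $P_1h(y)\le\log P_1e^h(x)+d(x,y)^2$, and
$|DP_th|^2\le P_t(h^2)/t$.
\item[(C4)] The heat kernel on one-forms provides matrices
$W_t(x,y)=W_t(y,x)^T$ with $\|W_t\|_\op\le e^{-t/2}$ such that
$DP_th(x)=\int W_t(x,y)Dh(y)\,P_t(x,dy)$ for scalar $h$.
\end{enumerate}
Applied to the coordinate functions, (C4) reads
\begin{equation}\label{down}
E(x)=e^t\int E(y)\,W_t(y,x)\,P_t(x,dy).
\end{equation}

A local substitute for $\Lambda$ is
\[
R(x,\theta)=\varphi(z+\theta)-\varphi(z)-\theta\cdot x\ \ge0 .
\]
For a positive definite matrix $A$, put $\Delta(A)=\Tr A-n-\log\det A$.

\begin{lem}\label{R}
\begin{enumerate}
\item[(i)] $\LL R(\cdot,\theta)\ge-R(\cdot,\theta)
+\Delta\big(E^{-1}\nabla^2\varphi(z+\theta)E^{-1}\big)$.
\item[(ii)] If $\theta\in4T_p$, then $R(\cdot,\theta)\prec4$ under $\mu$.
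\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $x'=\nabla\varphi(z+\theta)$. Use the second expression of $\LL$, the
inequality $\nabla V(x)\cdot(x'-x)\le V(x')-V(x)$, and \eqref{ma} at $z$ and at
$z+\theta$.

(ii) Let $\eta$ have bounded density with respect to $\mu$, and let $\eta^s$
be its image under $z\mapsto z+s\theta$. The function
\[
h(s)=H(\eta^s|\mu)=h(0)+\int\big(\varphi(z+s\theta)-\varphi(z)\big)\,d\eta
\]
satisfies $h'=\int\theta\cdot x\,d\eta^s\le h+p$. Also
$-\int\theta\cdot x\,d\eta\le h(0)+p$. Hence
$\int R\,d\eta\le(e+1)(h(0)+p)$, and the Gibbs variational formula gives the
claim.
\end{proof}

\subsection{A decoupling inequality}

We consider functions $F(x,\zeta)\ge0$ that are convex in $\zeta$, where
$\zeta$ ranges over a Euclidean space. The operators $\LL$ and $D$ act on $x$.
For a matrix $\sigma$ with columns $\sigma_1,\dots,\sigma_n$ in the
$\zeta$-space, let
\[
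\partial_\sigma DF=\sum_i\sigma_i\cdot\nabla_\zeta D_iF,\qquad
\partial^2_\sigma F=\sum_i\nabla^2_\zeta F\,\sigma_i\cdot\sigma_i .
\]

\begin{defi}
Let $\kappa,b\ge1$. We say that $F$ satisfies $S(\kappa,b)$ if, for every
$\sigma$,
\[
\LL F+2\,\partial_\sigma DF+b\,\partial_\sigma^2F\ge-\kappa F .
\]
\end{defi}

By the chain rule, if $F$ satisfies $S(1,b)$ then $F^k$ satisfies $S(k,b)$ for
every integer $k\ge1$.

\begin{rem}\label{smooth}
Our functions will be locally semiconvex in $(x,\zeta)$. For bounded $\zeta$,
their Lipschitz and semiconvexity constants will grow at most polynomially in
$x$. It is then enough to check inequalities such as $S(\kappa,b)$ almost
everywhere. They hold in the sense of distributions, since the singular part of
the Hessian and the symbol of the operator are both nonnegative. Mollification
in $\zeta$ preserves them. A subsequent mollification in $x$ creates an error
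that tends to $0$ in $L^1(\mu)$, uniformly for bounded $\zeta$ and $\sigma$. We
may thus compute as if $F$ were smooth.
\end{rem}

Let $(X_u)$ be the diffusion started from $e^f\mu$, and let $\zeta$ be a
bounded Lipschitz map. Put $W=W_u(X_u,X_0)$ and $\sigma=D\zeta(X_0)W^T$. Then,
with $F$ evaluated at $(X_u,\zeta(X_0))$,
\begin{equation}\label{ibp}
\E\big[\LL F+\partial_\sigma DF+DF\cdot W\,Df(X_0)\big]=0,
\qquad
\partial^2_\sigma F\le e^{-u}\,\partial^2_{D\zeta(X_0)}F .
\end{equation}
For $F=F_1(x)F_2(\zeta)$ the identity follows from reversibility, (C4) and
\[
\int\LL F_1\;P_u(e^fF_2\circ\zeta)\,d\mu
=-\int DF_1\cdot DP_u(e^fF_2\circ\zeta)\,d\mu .
\]
It extends by linearity and density. The inequality in \eqref{ibp} comes from
convexity in $\zeta$.

\begin{prop}\label{dec}
Let $F$ satisfy $S(\kappa,b)$, let $\xi$ be a bounded measurable map, and let
$(X_u)$ be the stationary diffusion. For $0<r\le1$ and $u\ge0$,
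\[
\E F\big(X_u,P_r\xi(X_0)\big)\le
\Big(C\max\Big\{1,\frac{b\,e^{-u}}r\Big\}\Big)^{\kappa}
\iint F(x,\xi(y))\,d\mu(x)\,d\mu(y).
\]
\end{prop}

\begin{proof}
By continuity we may assume $u>0$. View the left side as a function $U(w,r)$
of $w=u+r$ and $r$. Differentiating the heat kernel in one variable or in the
other, we get
\[
\partial_wU=\E\LL F,\qquad
\partial_rU=-\mathcal E,\quad\text{where}\quad
\mathcal E=\E\,\partial^2_{DP_r\xi(X_0)}F\ge0 .
\]
By \eqref{ibp} with $f=0$ we have $\E\,\partial_\sigma DF=-\partial_wU$. Apply
$S(\kappa,b)$ to the matrix $-m\sigma$, with $m\ge0$. This gives
\begin{equation}\label{char}
(1+2m)\,\partial_wU+b\,m^2e^{1-w}\,\mathcal E\ge-\kappa U .
\end{equation}
Let $w_0=\max\{u+r,\log(2eb/r)\}$. Take $m(w)=0$ for $w<w_0$ and
$m(w)=e^{(w-w_0)/2}$ for $w\ge w_0$. Starting from the given point, follow the
curve $r'(w)=-\frac12b\,m(w)e^{1-w}$. The total decrease of $r$ is
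$be^{1-w_0}\le r/2$, so the curve exists for all $w$. Along it, \eqref{char}
gives $dU/dw\ge-\kappa U/(1+2m)$, and
\[
\int_{u+r}^\infty\frac{dw}{1+2m(w)}\le w_0-u-r+1 .
\]
As $w\to\infty$ the two ends of the path become independent. Jensen's
inequality bounds the limit of $U$ by the double integral.
\end{proof}

\subsection{A truncated parallel coupling}\label{s23}

Parallel transport can stretch a frame arbitrarily in the coordinates $x$. We
shall turn the stretched directions towards an auxiliary noise, and pay for
this with the last term of \eqref{ric}.

Let $\gamma:[0,1]\to\R^n$ be a piecewise smooth curve starting at $x$, and let
$E_s$ be the parallel frame along it with $E_0=E(x)$. The metric is the Hessian
of $\varphi^*$, so $\dot E_s=\frac12\dot\tau\tau^{-1}E_s$. Hence
$\Gamma_s=E_s^{-1}\dot E_s=\frac12E_s^{-1}\dot\tau E_s^{-T}$ is symmetric, and
the last term of \eqref{ric} at $v=\dot\gamma$ is $|\Gamma_s|^2$. Put
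$\lambda=\int_0^1|\Gamma_s|\,ds$.

\begin{lem}\label{frame}
There is a symmetric matrix $\Theta$, depending continuously on $E_0^{-1}E_1$,
such that
\[
|\Theta|^2\le\lambda^2/2,\qquad E_1\cos\Theta=E_0(I+S),\qquad
\|S\|_\op\lesssim1,\qquad|S|\lesssim\lambda .
\]
\end{lem}

\begin{proof}
Write $E_0^{-1}E_s=O_sM_s$ with $O_s$ orthogonal and $M_s$ positive, with
eigenvalues $m_i$. In an eigenbasis of $M_s$, for almost every $s$,
\[
\frac{\dot m_i}{m_i}=\Gamma_{ii},\qquad
(O^T\dot O)_{ij}=\frac{m_i-m_j}{m_i+m_j}\,\Gamma_{ij}.
\]
So $|\log M_1|\le\lambda$ and $|O_1-I|\le\lambda$. Define $0\le\Theta\le\pi/2$
by $\cos\Theta=\min(1,e^3/M_1)$. Its rank is at most $\lambda^2/9$, and
$S=O_1\min(M_1,e^3)-I$. The claims follow.
\end{proof}

Suppose now that $\gamma$ is a minimizing geodesic from $x$ to $y$. Let
$\Theta$ be any symmetric matrix and $\alpha,\beta\in\R$. Consider the $2n$
columns of
\[
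\big(E_s\cos((\alpha+\beta s)\Theta),\ E_s\sin((\alpha+\beta s)\Theta)\big).
\]
Their values at $s=0$ and $s=1$, taken as diffusion coefficients, define a
generator $\mathcal A$ at $(x,y)$ whose two marginals are $\LL$. The sum of the
tensor squares of these columns is $\tau$. The squared lengths of their
covariant derivatives add up to $\beta^2|\Theta|^2$. The second variation
formula for the energy and \eqref{ric} therefore give
\begin{equation}\label{second}
\mathcal A\,\frac{d^2}2\le-\frac{d^2}2-\lambda^2+\beta^2|\Theta|^2 .
\end{equation}
On the cut locus this holds for the energy of the varied curves, which is an
upper barrier for $d^2/2$. The case $\Theta=0$ is the usual coupling by
parallel transport.

\section{Concentration of convex functions}\label{s3}

\begin{thm}\label{thm}
Let $X$ be a centered log-concave vector in $\R^n$ and let $g:\R^n\to\R$ be
convex with $\sigma_1(g)<\infty$. Then, for every $p\ge1$,
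\[
\|g(X)-\E g(X)\|_p\le C\big(\log\log(20n)\big)^4\,\sigma_p(g).
\]
\end{thm}

The subgradients of a norm lie in the dual unit ball, which gives the
following.

\begin{cor}
For every norm $N$ on $\R^n$, with dual norm $N_*$, and every $p\ge1$,
\[
\|N(X)-\E N(X)\|_p\le A_n\sup_{N_*(\theta)\le1}\|\theta\cdot X\|_p .
\]
\end{cor}

Here is the plan of the proof. Fix an integer $p\ge2$, write $T=T_p$, and
assume that $\nabla g$ takes values in $T$. We have to bound
$\int g\,d\eta-\int g\,d\mu$ when $H(\eta|\mu)\le p$. Convexity is used through
\begin{equation}\label{tangent}
\E g(Y)-\E g(\widetilde Y)\le\E\,\nabla g(Y)\cdot(Y-\widetilde Y),
\end{equation}
which is valid for any coupling. We first remove from $\nabla g$ a part that
takes only $e^{Cp}$ values. After that, only times between $L^{-C}$ and
$C\log L$ matter in the heat flow of $\eta$. On each time scale we build a
coupling for which $Y-\widetilde Y$ is a drift plus a martingale. Both parts
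are estimated with Proposition~\ref{dec}.

\subsection{Removing a net}

\begin{lem}\label{net}
There are a set $\NN\subset T$ with $\log\#\NN\lesssim p$ and a closed
symmetric convex set $\CC\subset2T$ such that $T\subset\NN+\CC$ and, under
$\mu$,
\[
\omega:=\sup_{\theta\in\CC}\ \tau\theta\cdot\theta\ \prec\ CL^8 .
\]
\end{lem}

\begin{proof}
\emph{Step 1. For each $j\ge1$ there is a function $Z_j\ge0$ such that
$\|Z_j\|_{jL}\lesssim L$ and
$\tau^{\otimes j}\le Z_j^j\int\tau^{\otimes j}d\mu$.}

Let $\bar M=\int\tau^{\otimes j}d\mu$ and
$M=\bar M^{-1/2}\tau^{\otimes j}\bar M^{-1/2}$. In the expression
$\LL M-\sum_i(D_iM)M^{-1}(D_iM)$, the terms in which two different factors are
differentiated cancel. By \eqref{he} this expression is at least $-jM$. Thus
$M\zeta\cdot\zeta$ satisfies $S(j,2)$, and Proposition~\ref{dec} gives
\[
\|M^{1/2}P_r\xi\|_2^2\le(C/r)^j\,\|\xi\|_2^2 .
\]
For an integer $q\ge2$ put $t_q=\int\Tr M^q\,d\mu$ and $\xi=M^{q/2}$. The
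Stroock--Varopoulos inequality, applied entrywise in an eigenbasis, gives
\[
\int|D\xi|^2d\mu\le q\int\sum_i\la D_iM^{q-1},D_iM\ra\,d\mu\le qj\,t_q .
\]
By Jensen's inequality for the spectral measure and by Cauchy--Schwarz,
\[
e^{-rqj}\,t_q\le\int\la\xi,P_r\xi\ra\,d\mu
\le t_{q-1}^{1/2}\,(C/r)^{j/2}\,t_q^{1/2}.
\]
With $r=1/q$ this is $t_q\le(Cq)^jt_{q-1}$. Since $t_1=n^j$, the choice
$q=\lceil L\rceil$ proves the claim for $Z_j=\|M\|_\op^{1/j}$. (The dimension
of a tensor power is used in a similar way in \cite{LN}.)

\emph{Step 2. Few eigenvalues of $\tau$ are large.}

Let $\Pi$ be a subspace of dimension $j$, let $\tau_\Pi$ be the compression of
$\tau$ to it, and let $T'=T_j\cap\Pi$. By Paouris' inequality \cite{Pa}, the
mean of $\|\theta\cdot X\|_j$ over the unit sphere of $\Pi$ is $\lesssim\sqrt j$.
So $\vol(T')^{1/j}\gtrsim1$, and $\vol(T'^\circ)^{1/j}\lesssim1/j$ by
Santal\'o's inequality.

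Put $\bar R=\sup_{2T'}R(x,\cdot)$. By convexity, the gradient of $R(x,\cdot)$
within $\Pi$ maps $T'$ injectively into $\bar R\,T'^\circ$. Hence the mean of
$\det\tau_\Pi(z+\theta)$ over $\theta\in T'$ is at most $(C\bar R/j)^j$. Since
$e^{-\varphi(z+\theta)}\le e^{-\varphi(z)-\theta\cdot x}$, we obtain
\[
\int\det\tau_\Pi\,d\mu\le
\int(C\bar R/j)^j\exp\Big(\sup_{\theta\in T'}\theta\cdot x\Big)d\mu\le C^j .
\]
For the last inequality, place a polytope with at most $5^j$ vertices between
$2T'$ and $4T'$. Then use Cauchy--Schwarz and Lemma~\ref{R}(ii), with $j$ in
place of $p$.

Test Step 1 on the exterior product of the top $j$ eigenvectors of $\tau$. It
follows that the $j$-th largest eigenvalue is $\lesssim Z_j$. Let $a=CL$ with
$C$ large, and let $\tau_+=\tau\mathbf 1_{\tau>a}$. Markov's and H\"older's
inequalities give
\begin{equation}\label{rank}
\mu(\operatorname{rank}\tau_+\ge j)\le e^{-20jL},\qquad
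\|\Tr\tau_+\|_2\lesssim1 .
\end{equation}

\emph{Step 3. A Gaussian average.}

Let $\nu_k(\theta)=\|\tau_+\theta\cdot\theta\|_k^{1/2}$, which is a seminorm,
and let $\mathbf g$ be a standard Gaussian vector. With $U=eP_1\tau_+$ we have
$\tau_+\le\tau\le eP_1\tau\le ea+U$. Therefore
\[
\tau_+^{1/2}=B+B'U^{1/2},\qquad
B=ea\,\tau_+^{1/2}(ea+U)^{-1},\quad B'=\tau_+^{1/2}(ea+U)^{-1}U^{1/2},
\]
where $\|B'\|_\op\le1$, $\|B\|_\op^2\le ea$ and
$\operatorname{rank}B\le\operatorname{rank}\tau_+$. By \eqref{rank} and (C2),
\[
\E\nu_k(\mathbf g)\le C\sqrt{ak}+\sqrt e\;\E\nu_{k'}(\mathbf g),
\qquad k'-1=(k-1)/e .
\]
Start from $k=p$ and iterate $\lceil\log p\rceil$ times. As
$\E\nu_2(\mathbf g)\lesssim1$ by \eqref{rank}, we get
$\E\nu_p(\mathbf g)\lesssim\sqrt{Lp}\,\log p$.

\emph{Step 4. Covering.}

Let $\CC=\{\theta\in2T:\ \|\tau\theta\cdot\theta\|_p\le CL^7p\}$. Assume first
that $p\le n^2$. Bizeul and Klartag \cite{BK} proved an estimate which implies
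that $\E N(\mathbf g)\lesssim L^2\,\E N(X)$ for every seminorm $N$ and every
isotropic log-concave $X$. If $T$ contains $\lceil e^p\rceil$ points $\theta_i$
at mutual Euclidean distances at least $\rho$, Sudakov's inequality gives
\[
\rho\sqrt p\lesssim\E\max_i|\theta_i\cdot\mathbf g|
\lesssim L^2\,\E\max_i|\theta_i\cdot X|\lesssim L^2p .
\]
So $T$ is covered by $e^p$ Euclidean balls of radius $CL^2\sqrt p$. By the dual
Sudakov inequality \cite[Section~3.3]{LT} and Step 3, each of these balls is
covered by $e^{Cp}$ sets of $\nu_p$-diameter $CL^{7/2}\sqrt p$. Choose a point
in each nonempty piece of $T$. Since
$\|\tau\theta\cdot\theta\|_p\le a|\theta|^2+\nu_p(\theta)^2$, these points form
a suitable $\NN$.

If $p>n^2$, take for $\NN$ a Euclidean $1$-net of $T$. It has at most
$(3p)^n\le e^{Cp}$ points, and $\|\tau\theta\cdot\theta\|_p\lesssim pL|\theta|^2$
by Step 1, (C2) and $\tau\le e^tP_t\tau$.

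In both cases, Step 1 with $j=p$, tested on $\theta^{\otimes p}$, gives
$\|\omega\|_p\lesssim L^8p$. Finally $\omega\le e^tP_t\omega$, so (C2) gives
$\|\omega\|_k\lesssim(k/p)\|\omega\|_p$ for $k\ge p$.
\end{proof}

From now on $K=2^J$ is chosen so that $\omega\prec K$ and
$2\le J\lesssim\log L$.

\subsection{Two energies}

For $a\in\{3,4\}$ define
\[
G(x,\zeta)=\sum_{j=0}^{J-1}2^jR(x,2^{-j}\zeta)+2^{-J}\tau\zeta\cdot\zeta,
\qquad
\Phi_a(x,\zeta)=\sup_y\big\{\zeta\cdot(y-x)-a\,d(x,y)^2\big\}.
\]
The first function will control the martingale and the second the drift. Both
are of the type described in Remark~\ref{smooth}. Put
$M_j=E^{-1}\nabla^2\varphi(z+2^{-j}\zeta)E^{-1}$ for $j<J$, and $M_J=I$. By
Lemma~\ref{R} and \eqref{he},
\begin{equation}\label{deficit}
\LL G\ge-G+\delta,\qquad
\delta(x,\zeta):=\sum_{j<J}2^j\Delta(M_j)+2^{-J}Q\zeta\cdot\zeta\ \ge0 .
\end{equation}

\begin{lem}\label{matrix}
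For all matrices $\sigma$ and $S$ with $\|S\|_\op\lesssim1$,
\begin{gather}
|\la\sigma,ES\ra|\lesssim(|S|^2+\delta)^{1/2}\,(\partial^2_\sigma G)^{1/2},
\label{light}\\
\LL\Phi_a+2\,\partial_\sigma D\Phi_a+\partial^2_\sigma\Phi_a
\ge-\Phi_a-\tfrac12\delta-C\,\partial^2_\sigma G .\label{phi}
\end{gather}
Moreover $G+\Phi_a$ satisfies $S(1,CJ^2)$.
\end{lem}

\begin{proof}
Let $B=E\sigma$, so that
$\partial_\sigma^2G\ge\sum_{j\le J}2^{-j}|M_j^{1/2}B|^2$. The spectral subspace
$\{M_j<1/2\}$ has dimension $\lesssim\Delta(M_j)$. Let $V_j$ be the sum of
these subspaces over the indices $\ge j$, so that $V_J=0$. The projection of
$B$ on $V_j^\perp$ has norm at most $\sqrt2\,|M_j^{1/2}B|$. Split $\R^n$ into
$V_0^\perp$ and the spaces $V_j\cap V_{j+1}^\perp$, whose dimensions are
$\lesssim\Delta(M_j)$. This gives
\[
|\la B,S\ra|\lesssim|S|\,|M_0^{1/2}B|
+\sum_{j<J}\Delta(M_j)^{1/2}\,|M_{j+1}^{1/2}B| ,
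\]
and \eqref{light} follows by Cauchy--Schwarz.

Next,
\[
\partial_\sigma DG=\sum_{j<J}\la B,M_j-I\ra
+2^{1-J}\sum_i\sigma_i\cdot(D_i\tau)\zeta .
\]
We treat the positive part of $M_j-I$ by Cauchy--Schwarz, using
$|M_j^{-1/2}(M_j-I)_+|^2\lesssim\Delta(M_j)$. We treat the negative part by
\eqref{light} with $S=(I-M_j)_+$, for which $|S|^2\le2\Delta(M_j)$. The last
sum is at most $(Q\zeta\cdot\zeta)^{1/2}|B|$. Altogether,
\begin{equation}\label{cross}
|\partial_\sigma DG|\lesssim J\,(\delta\,\partial^2_\sigma G)^{1/2}.
\end{equation}

Now let $(x,\zeta)$ be a point where $\Phi_a$ is twice differentiable, and let
$y$ be a maximizer. Join $x$ to $y$ by a minimizing geodesic, and take $\Theta$
and $S$ from Lemma~\ref{frame}. Vary $(x,y)$ as in Section~\ref{s23}, with
$\alpha=0$ and $\beta=1$, and vary $\zeta$ along the columns of $(\sigma,0)$.
This produces a lower barrier for $\Phi_a$. By $\LL x=-x$ and \eqref{second},
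the left side of \eqref{phi} is at least
\[
-\zeta\cdot(y-x)+2\la\sigma,ES\ra+a\,d^2+a\lambda^2
\ \ge\ -\Phi_a+c|S|^2+2\la\sigma,ES\ra .
\]
With \eqref{light} this proves \eqref{phi}. Adding \eqref{deficit},
\eqref{phi} and \eqref{cross} gives $S(1,CJ^2)$.
\end{proof}

Let $\theta\in\CC$. By convexity $2^jR(\cdot,2^{-j}\theta)\le R(\cdot,\theta)$,
so Lemmas~\ref{R} and~\ref{net} give $G(\cdot,\theta)\prec CJ$. If $\ell$
denotes the linear function $\theta\cdot x$, then (C3) gives
\[
\ell(y)=eP_1\ell(y)\le e\log P_1e^\ell(x)+e\,d(x,y)^2 ,
\]
whence $\Phi_a(\cdot,\theta)\prec C$. Apply Proposition~\ref{dec} to
$(G+\Phi_a)^k$ for all $k\ge p$. For every measurable $\xi:\R^n\to\CC$ and
$0<r\le1$ we obtain, under the stationary law,
\begin{equation}\label{key}
(G+\Phi_a)\big(X_u,P_r\xi(X_0)\big)\prec CJ
\qquad\text{if }u\ge\log(J^2/r).
\end{equation}

\subsection{Estimates along the diffusion}

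Let $\eta=e^f\mu$ be a probability measure, with $f$ bounded and Lipschitz and
$H(\eta|\mu)\le p$. Fix $0<s\le1$ and a measurable $\xi:\R^n\to\CC$. Let
$(X_r)_{r\ge0}$ have the law of the stationary diffusion weighted by
$e^{f(X_s)}$. Thus $X_r$ has law $\eta_{|r-s|}$, and the process is an
$\LL$-diffusion in each direction away from time $s$. Put
\[
\zeta_r(x)=\E[\xi(X_0)\,|\,X_r=x].
\]
Then $\zeta_r=P_r\xi$ for $r\le s$, and $\zeta_r(X_r)$ is a martingale as $r$
decreases. In the next statement all fields are evaluated at $X_r$.

\begin{prop}\label{three}
Let $S_r$ be measurable matrix fields with $\|S_r\|_\op\lesssim1$. For
$0<r\le s$,
\begin{equation}\label{ea}
|\E\la D\zeta_r,ES_r\ra|\lesssim
\min\big\{J^2/r,\sqrt{K/r}\big\}\,\big(p+\E|S_r|^2\big).
\end{equation}
For $s\le\rho\le\min(2s,1)$,
\begin{align}
\int_s^\rho|\E\la D\zeta_r,ES_r\ra|\,dr
&\lesssim J^2\Big(p+\frac1\rho\int_s^\rho\E|S_r|^2dr\Big),\label{eb}\\
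\int_s^\rho|\E\,\zeta_r\cdot E\,Df_{r-s}|\,dr&\lesssim J^3p .\label{ec}
\end{align}
\end{prop}

\begin{proof}
Take any $0<\rho\le\min(2s,1)$. Start a new $\LL$-diffusion $(Y_u)$ from
$X_\rho$, conditionally independent of the path. Put $u_0=\log(2J^2/\rho)$ and
let $u$ be an independent uniform variable on $[u_0,u_0+1]$. Let $F$ be any of
$G,\Phi_3,\Phi_4$. We evaluate $F$ and $\delta$ at $(Y_u,\zeta_r(X_r))$, and we
claim that
\begin{equation}\label{bottom}
\E F+\E\delta\lesssim Jp\quad(\rho/2\le r\le\rho),\qquad
\int_{\rho/2}^\rho\E\,\partial^2_{D\zeta_r}F\,dr\lesssim Jp .
\end{equation}
Indeed, the law of $(X_{\rho/2},Y_u)$ has entropy at most $p$ with respect to
that of a stationary pair. So \eqref{key} bounds $\E F$ at $r=\rho/2$, for each
fixed $u\ge u_0$. It\^o's formula for the martingale $\zeta_r(X_r)$, with $Y_u$
fixed, then bounds both the integral and $\E F$ for the other values of $r$.
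It\^o's formula in $u$ and \eqref{deficit} bound $\E\delta$.

\emph{Proof of \eqref{ea}.} Take $\rho=r$ and $r'\in[r/2,r]$. By (C4) and
\eqref{down},
\[
\E\la D\zeta_r,ES_r\ra=\E\,e^{u/2}\big\la D\zeta_{r'}(X_{r'}),E(Y_u)S'\big\ra ,
\]
where $S'=e^{u/2}W_u(Y_u,X_r)\,S_r\,W_{r-r'}(X_r,X_{r'})$. Both norms of $S'$
are at most those of $S_r$. Apply \eqref{light} at $(Y_u,\zeta_{r'}(X_{r'}))$,
average over $r'$ and use \eqref{bottom}. The result is at most a constant
times
\[
\frac J{\sqrt r}\,\big(\E|S_r|^2+Jp\big)^{1/2}\Big(\frac{Jp}r\Big)^{1/2},
\]
which gives the first bound. For the second, apply (C3) with the matrix $E(x)$
frozen. It gives $|E(x)D\zeta_r(x)|^2\le\omega(x)/r$, and
$\E\omega(X_r)\le2Kp$.

\emph{Proof of \eqref{eb}.} For $s\le r\le\rho$, the law of $Y_u$ given $X_r$
and $u$ is $P_v(X_r,\cdot)$, where $v=u+\rho-r$ and $e^v\lesssim J^2/\rho$. Use
\eqref{down}, \eqref{light} and \eqref{bottom} as above, now with $r'=r$, and
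apply Cauchy--Schwarz in $r$.

\emph{Proof of \eqref{ec}.} With the same $v$, let $W=W_v(Y_u,X_r)$ and
$w=W\,Df_{r-s}(X_r)$. By \eqref{down},
\[
\E\,\zeta_r\cdot E\,Df_{r-s}=\E\,e^v\,\zeta_r\cdot E(Y_u)\,w .
\]
A maximizer $y$ for $\Phi_4$ satisfies $d(x,y)^2\le\Phi_3-\Phi_4\le\Phi_3$.
Hence $|D\Phi_4+E\zeta|\le8\,\Phi_3^{1/2}$. Now use \eqref{ibp} for $\Phi_4$,
with $\sigma=D\zeta_rW^T$, and \eqref{phi} for the matrix $\sigma/2$. For fixed
$u$,
\begin{align*}
-\E\,\zeta_r\cdot E(Y_u)w
&\le-\E\big[\LL\Phi_4+\partial_\sigma D\Phi_4\big]+8\,\E\,\Phi_3^{1/2}|w|\\
&\lesssim\E[\Phi_3+\delta]
+e^{-v}\Big(\E\,\partial^2_{D\zeta_r}(\Phi_4+G)+I_{r-s}\Big).
\end{align*}
Multiply by $e^v$, average in $u$ and integrate in $r$. By \eqref{bottom} and
(C1), the right side contributes $\lesssim J^3p$. Replacing $\xi$ by $-\xi$
gives the other sign.
\end{proof}

\subsection{Upper deviations}\label{s34}

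Let $\eta$ be as above, and let $g$ be smooth and convex with $\nabla g\in T$.
Put $m(s)=\int g\,d\eta_s$. By Lemma~\ref{net} we can write
$\nabla g=\xi_0+\xi$, with measurable $\xi_0\in\NN$ and $\xi\in\CC$. Under $\mu$
we have $\max_{\theta\in\NN}|\theta\cdot x|\prec C$. So if the laws of $Y$ and
$\widetilde Y$ have entropy at most $p$, then \eqref{tangent} becomes
\begin{equation}\label{reduced}
\E g(Y)-\E g(\widetilde Y)\le Cp+\E\,\xi(Y)\cdot(Y-\widetilde Y).
\end{equation}

\medskip\noindent\emph{Very small and very large times.}

\begin{lem}\label{ends}
If $s\le2/K$, then $m(0)-m(s)\lesssim p$. If $s\ge\log K$, then
$m(s)-\int g\,d\mu\lesssim p$.
\end{lem}

\begin{proof}
In both cases (C1) provides a coupling for which $d=d(Y,\widetilde Y)$
satisfies $\E d^2\lesssim p/K$. Put $Z=\log P_1e^{\omega/K}(Y)$, so that
$\E Z\le2p$. By (C3), $\omega\le eP_1\omega\le eK(Z+d^2)$ along a minimizing
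geodesic from $Y$ to $\widetilde Y$. Hence
\[
\E\,\xi(Y)\cdot(Y-\widetilde Y)\le\E\,d\sqrt{eK(Z+d^2)}\lesssim p .\qedhere
\]
\end{proof}

\noindent\emph{Intermediate times.}

\begin{prop}\label{step}
For $0<t\le1/4$,
\[
\iint_{t\le s\le s'\le3t}\big(m(s)-m(s')\big)_+\,ds\,ds'\lesssim t^2J^3p .
\]
\end{prop}

\begin{proof}
Fix $h=s'-s\in(0,2t]$. Start a process $X^0_v$, $v\ge0$, from $\eta_{h/2}$ and
let it solve
\[
dX^0=-X^0dv+2E(X^0)\,\mathbf b_v\,dv+\sqrt2\,E(X^0)\,dB,\qquad
\mathbf b_v=Df_{h/2-v}(X_v^0)\,\mathbf 1_{v<h/2}.
\]
It runs the heat flow backwards, has law $\eta$ at time $h/2$, and then moves
freely. We couple it with an $\LL$-diffusion started from the same point.

To stay away from the cut locus we use a chain of $N+1$ particles, in the
spirit of \cite{ACT}. They all start at $X_0^0$. Join consecutive particles by
minimizing geodesics, of lengths $d_1,\dots,d_N$. Let $E_j$ be the frame
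$E(X^0)$ transported to $X^j$ along this broken geodesic. Let $\lambda$,
$\Theta$ and $S$ be given by Lemma~\ref{frame} for the whole broken geodesic.
With an independent Brownian motion $B'$, put
\[
dX^j=-X^jdv+2\Big(1-\frac jN\Big)E_j\mathbf b_v\,dv
+\sqrt2\,E_j\Big(\cos\frac{j\Theta}N\,dB+\sin\frac{j\Theta}N\,dB'\Big).
\]
Let $\ell^2=N\sum_jd_j^2$, and stop when $\ell$ or $|X^0|$ reaches a large
value $\mathcal R$. For $N$ large in terms of $\mathcal R$, all the $d_j$ stay
below the injectivity radius. The coefficients are then bounded and continuous
in space, so a weak solution exists. After the stopping time, set $S=0$, freeze
$\ell$, and let $X^N$ continue as an $\LL$-diffusion with independent noise. In
any case $X^N$ is an $\LL$-diffusion.

Apply \eqref{second} to each link, with $\beta=1/N$, and sum over the links by
Cauchy--Schwarz. Before the stopping time, the drift of $\ell^2/2$ is at most
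\[
2|\mathbf b|\,\ell-\lambda^2+|\Theta|^2\le2|\mathbf b|\,\ell-\lambda^2/2 .
\]
By (C1), $\int(\E|\mathbf b_v|^2)^{1/2}dv\le\sqrt{hp}$. It follows that
\begin{equation}\label{budget}
\sup_v\E\ell_v^2\lesssim hp,\qquad\int_0^\infty\E|S(v)|^2\,dv\lesssim hp .
\end{equation}
In particular, the probability of stopping before time $1$ tends to $0$ as
$\mathcal R\to\infty$. Note that the construction does not depend on $s$.

Now let $\rho=s+h/2$, so that $\rho\le\min(2s,1)$. At time $\rho$ the processes
$X^0$ and $X^N$ have laws $\eta_s$ and $\eta_{s+h}$. Moreover
$X_r=X^0_{\rho-r}$ is the process of Proposition~\ref{three}. The martingale
$\zeta_{\rho-v}(X_v^0)$ has differential $\sqrt2\,D\zeta\,dB$. Before the
stopping time,
\[
d(X^0-X^N)=-(X^0-X^N)\,dv+2E\mathbf b\,dv-\sqrt2\,ES\,dB
-\sqrt2\,E_N\sin\Theta\,dB' .
\]
Put $S_r(X_r)=\E[S(\rho-r)\,|\,X_r]$. It\^o's formula gives
\[
\E\,\xi(X^0_\rho)\cdot(X^0_\rho-X^N_\rho)
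=2\int_s^\rho e^{-r}\,\E\,\zeta_r\cdot E\,Df_{r-s}\,dr
-2\int_0^\rho e^{-r}\,\E\la D\zeta_r,ES_r\ra\,dr+o(1),
\]
where $o(1)\to0$ as $\mathcal R\to\infty$, uniformly in $s$.

Let $k(r)=\min\{J^2/r,\sqrt{K/r}\}$, so that $\int_0^1k\lesssim J^3$. By
\eqref{reduced}, \eqref{budget} and Proposition~\ref{three},
\[
\big(m(s)-m(s+h)\big)_+\lesssim
J^3p+\int_0^sk(r)\,\E|S(s+h/2-r)|^2\,dr+o(1).
\]
Integrate over $s\in[t,3t-h]$. By Fubini's theorem and \eqref{budget}, the
result is $\lesssim tJ^3p+o(1)$. Let $\mathcal R\to\infty$ and integrate over
$h$.
\end{proof}

\begin{prop}\label{upper}
$\int g\,d\eta-\int g\,d\mu\lesssim J^4p$.
\end{prop}

\begin{proof}
Let $s_0=1/K$, $t_i=\min(s_i,1/4)$ and $s_{i+1}=s_i+t_i/2$. Let $m_i$ be the
mean of $m$ over $[s_i,s_{i+1}]$. Proposition~\ref{step}, applied with $t=t_i$
to the measure $\eta_{s_i-t_i}$, gives $m_i-m_{i+1}\lesssim J^3p$. After $O(J)$
steps we have $s_i\ge\log K$. Lemma~\ref{ends} deals with the two ends.
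\end{proof}

\subsection{Lower deviations and end of the proof}

\begin{proof}[Proof of Theorem~\ref{thm}]
Let first $\mu$ be regular and $g$ smooth, and let $k\ge2$ be an integer.
Suppose that $\mu(g>t)>e^{-k}$. Then $\mu$ conditioned on $\{g>t\}$ can be
approximated by measures $\eta$ as above with entropy at most $k$.
Proposition~\ref{upper} at level $k$, applied to $c_0kg/\sigma_k(g)$, shows that
\[
\mu\big(g>\E g+C(\log L)^4\sigma_k(g)\big)\le e^{-k}.
\]
Integrating over $k\ge p$ with the help of \eqref{borell}, we get
\begin{equation}\label{plus}
\|(g(X)-\E g(X))_+\|_p\le A\,\sigma_p(g),\qquad A=C(\log L)^4,\quad p\ge1 .
\end{equation}
This inequality is invariant under linear changes of variables. By
approximation it holds for every centered log-concave vector and every convex
Lipschitz $g$.

For the lower deviations we apply \eqref{plus} to another log-concave measure.
Let $p\ge2$ be an integer, and normalize $g$ so that $\sigma_p(g)=\varepsilon p/A$,
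where $\varepsilon$ is a small universal constant. Suppose that
$\mu(g\le t)\ge e^{-p}$. Put
\[
h=(g-t)_+,\qquad Z=\int e^{-h}d\mu\in[e^{-p},1],\qquad\nu=Z^{-1}e^{-h}\mu .
\]
The measure $\nu$ is log-concave and $\nu\le e^p\mu$. So the quantity
$\sigma_p(h)$, computed for $\nu$ after centering, is at most $2e\,\sigma_p(g)$.
By \eqref{plus} and \eqref{borell}, $(h-\int h\,d\nu)_+\prec1/2$ under $\nu$ if
$\varepsilon$ is small enough. Therefore
\[
\int h\,d\mu-\int h\,d\nu\le\tfrac12\big(p+H(\mu|\nu)\big).
\]
Now $H(\mu|\nu)=\int h\,d\mu+\log Z\le\int h\,d\mu$, while
$\int h\,d\nu=-\log Z-H(\nu|\mu)\le p$. Hence $\E g-t\le\int h\,d\mu\le3p$.
Undoing the normalization,
\[
\mu\big(g<\E g-3A\,\sigma_p(g)/\varepsilon\big)\le e^{-p}
\]
for every integer $p\ge2$. We integrate as before.
\end{proof}

\section{Modified logarithmic Sobolev and transportation inequalities}\label{s4}

Let $\mu$ be a centered log-concave measure on $\R^n$ with a density. Put
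\[
\bar\Lambda(\theta)=\max\{\Lambda(\theta),\Lambda(-\theta)\},\qquad
c(v)=\bar\Lambda^*(v/B_n),\qquad B_n=32eA_n ,
\]
and $Q_ch(x)=\inf_y\{h(y)+c(x-y)\}$. For the products of the measures
$e^{-|x|^\alpha}$, the functions $\bar\Lambda$ and $\bar\Lambda^*$ are, up to
constants depending on $\alpha$, the energy and the cost of \cite{GGM}.

\begin{thm}\label{cons}
The following statements hold with a universal constant $C$.
\begin{enumerate}
\item[(i)] For every convex $h$ bounded from below,
\[
\int e^{Q_ch}\,d\mu\int e^{-h}\,d\mu\le e^C .
\]
\item[(ii)] For every convex $g$ with $\int|g|e^g\,d\mu<\infty$,
\[
\Ent_\mu(e^g)\le\int\big(\bar\Lambda(2B_n\nabla g)+C\big)\,e^g\,d\mu .
\]
\item[(iii)] For every probability measure $\nu$,
\[
\inf_{Y\sim\nu,\ X\sim\mu}\E\,c\big(Y-\E[X|Y]\big)\le H(\nu|\mu)+C .
\]
\end{enumerate}
\end{thm}

\begin{proof}
Let $\mathcal Z_p$ be the polar of $\{\theta:\|\theta\cdot X\|_p\le1\}$. Take
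$s=p/(p+\bar\Lambda(\theta))$. Then $\bar\Lambda(s\theta)\le p$, and the
inequality $|y|^p\le(p/es)^pe^{s|y|}$ gives
$\|\theta\cdot X\|_p\le2(p+\bar\Lambda(\theta))$. So
$\bar\Lambda^*(v/2)\le p$ on $\mathcal Z_p$, and by convexity $c\le p/4$ on
$4eA_n\mathcal Z_p$.

Let $U$ be a closed convex set and let $q=\max\{1,-\log\mu(U)\}$. The distance
$\delta_p$ to $U$, in the norm with unit ball $\mathcal Z_p$, is convex and
satisfies $\sigma_p(\delta_p)\le1$. It vanishes on $U$. For $p\ge q$,
Theorem~\ref{thm} therefore gives $\E\delta_p\le eA_n$, and then
$\|\delta_p\|_p\le4A_n$. Thus $c_U(x)=\inf_{y\in U}c(x-y)$ exceeds $p/4$ with
probability at most $e^{-p}$, and
\[
\int e^{c_U}\,d\mu\lesssim\mu(U)^{-1/4}.
\]

(i) Normalize $h$ so that $1=\int e^{-h}d\mu=\int_\R e^{-t}\mu(h\le t)\,dt$.
There is a $t$ with $\mu(h\le t)>(e^t/2)^4$, since otherwise the integral would
be at most $2/3$. For $U=\{h\le t\}$ we have $Q_ch\le t+c_U$, and (i) follows.

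By Jensen's inequality and the entropy inequality, (i) implies
\begin{equation}\label{dual}
\int Q_ch\,d\nu-\int h\,d\mu\le H(\nu|\mu)+C .
\end{equation}

(ii) Assume that $\nu=e^g\mu$ is a probability measure, so that
$\int g\,d\mu\le0$. Apply \eqref{dual} to $h=\max(2g,-k)$ and let $k\to\infty$.
By convexity, $Q_ch\ge2g-\bar\Lambda(2B_n\nabla g)$. As
$\int g\,d\nu=H(\nu|\mu)$, we obtain (ii).

(iii) This is \eqref{dual} combined with the Kantorovich duality for
barycentric costs \cite{GRST,BBP}. That duality identifies the infimum with the
supremum of the left side of \eqref{dual} over convex Lipschitz functions $h$
bounded from below.
\end{proof}

\begin{rem}
The dimension enters only through Lemma~\ref{net}, which fixes the number $J$
of scales. In the proof of the upper deviations, convexity of $g$ enters only
through \eqref{tangent}. For a general Lipschitz function the gradient would
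have to be evaluated between the two coupled processes, where we have no
analogue of \eqref{key}. We have not removed either restriction, nor the
additive constants in Theorem~\ref{cons}.
\end{rem}

\end{document}
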